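\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\Fq{\mathbb F_q}
\def\Ql{\overline{\mathbb Q}_l}
\def\AA{\mathbb A}
\def\Gm{\mathbb G_m}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\fB{\mathfrak B}
\def\fa{\mathfrak a}
\def\fg{\mathfrak g}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fsl{\mathfrak{sl}}
\def\bd{\mathbf d}
\def\bj{\mathbf j}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

\title[Horospherical orbits at polynomial times]{\sc Horospherical Orbits at Polynomial Times in Positive Characteristic}
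\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the function field analogue of Shah's sparse equidistribution conjecture when the constant field is large and fixed. On a compact congruence quotient of $\SL_2(\Fq((1/t)))$, every horocycle orbit equidistributes along the values of a polynomial of any degree prime to the characteristic, with a power saving. The result extends to $\SL_m$, to prime arguments, and to several polynomials of distinct degrees simultaneously. On non-compact quotients it holds under a Diophantine condition.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K=\Fq(t)$, of characteristic $p$, and let $A=\Fq[t]$. Put $\tau=1/t$ and let $k=\Fq((\tau))$, with ring of integers $O$ and $|\tau|=1/q$. Let $m\ge2$ and $G=\SL_m(k)$. Fix a central simple $K$-algebra $\mathcal D$, an identification $\mathcal D\otimes_Kk=M_m(k)$, and an $A$-order $\cR\subset\mathcal D$. For $0\ne\fa\in A$ let $\Gamma(\fa)=G\cap(1+\fa\cR)$. Let $\Gamma$ be a congruence lattice, so $\Gamma(\fa)\subset\Gamma\subset\Gamma(1)$ for some $\fa$, and give $X=G/\Gamma$ its invariant probability measure. The lattice is uniform exactly when $\mathcal D$ is a division algebra. For $v\in k^{m-1}$ let
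$$u(v)=\begin{pmatrix}I_{m-1}&v\\0&1\end{pmatrix},\qquad s(\lambda)=\diag(\lambda,\dots,\lambda,1),\qquad s=s(\tau).$$
The group $U=\{u(v)\}$ is horospherical, and for $m=2$ it gives the horocycle flow. With $\|\cdot\|$ the maximum norm, define the height
$$\hgt(g\Gamma)=\hgt(g)=\max_{0\ne\xi\in\cR}\|g\xi g^{-1}\|^{-1}\qquad(g\in\GL_m(k)).$$

Let $\cM_r\subset A$ be the set of monic polynomials of degree $r$. For $Q\in k[T]$ and $a\in A^{m-1}$ write $Q(a)=(Q(a_1),\dots,Q(a_{m-1}))$. Let $w$ be the constant function $1$, the von Mangoldt function $\Lambda$, or the M\"obius function $\mu$ on monic polynomials, and put $\bar w=1,1,0$ respectively. Our main result is the following.

\begin{thm}\label{main}
Let $Q_1,\dots,Q_\kappa\in k[T]$ have degrees $1\le D_1<\dots<D_\kappa=D$. Assume that
$$p\nmid2mD_1\cdots D_\kappa\qquad\text{and}\qquad q>(2D+3)^{100m^5D^4}.$$
There is $\delta=\delta(X,D)>0$ with the following property. For locally constant, compactly supported functions $f_1,\dots,f_\kappa$ on $X$ and points $x_1,\dots,x_\kappa\in X$, put
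$$\mathcal E_r=\frac1{q^{(m-1)r}}\sum_{a\in\cM_r^{m-1}}\prod_{j=1}^{m-1}w(a_j)\prod_{i=1}^\kappa f_i\big(u(Q_i(a))x_i\big)-\bar w\prod_{i=1}^\kappa\int_Xf_i .$$
\begin{itemize}
\item[(i)] If $\Gamma$ is uniform, then $|\mathcal E_r|\ll q^{-\delta r}$ uniformly over all $x_1,\dots,x_\kappa\in X$.
\item[(ii)] If $\Gamma$ is non-uniform, then $|\mathcal E_r|\ll\max_i\hgt(s^{D_ir}x_i)^{m^2}q^{-\delta r}$ uniformly for $x_1,\dots,x_\kappa$ in a compact set.
\end{itemize}
The implied constants do not depend on $r$.
\end{thm}

The field is fixed and $r\to\infty$. The case of a single polynomial gives

\begin{cor}\label{corollary}
Let $Q\in k[T]$ have degree $D\ge1$, with $p$ and $q$ as above.
\begin{itemize}
\item[(a)] Let $m=2$ and let $X$ be compact. For every $x\in X$ the points $u(Q(a))x$, $a\in\cM_r$, equidistribute as $r\to\infty$. The same holds when $a$ is restricted to irreducible polynomials.
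\item[(b)] Let $m=2$ and let $X$ be non-compact. The conclusions of {\rm(a)} hold whenever $\hgt(s^nx)=q^{o(n)}$. For every non-periodic $x$ they hold along a subsequence, so $u(Q(A))x$ is dense.
\item[(c)] Let $m$ be arbitrary and let $X$ be compact. Let $g$ run over the upper unitriangular matrices with entries $Q(a_{ij})$, $a_{ij}\in\cM_r$, above the diagonal. For every $x\in X$ the points $gx$ equidistribute.
\end{itemize}
\end{cor}

Mohammadi~\cite{Mo} proved unique ergodicity of horospherical actions on compact congruence quotients in positive characteristic, and equidistribution of orbits of maximal horospherical subgroups in the non-compact case. Those results concern full pieces of orbits. Theorem~\ref{main} samples a horocycle of length $R$ at only about $R^{1/D}$ points.

Over the reals, equidistribution of horocycle orbits at polynomial and at prime times is a conjecture of Shah~\cite{Sh} and Margulis~\cite{Ma}; see also~\cite{Go}. Bourgain's theorem~\cite{Bo} gives it for almost every point. Much less is known for individual points. Venkatesh~\cite{Ve} treated the times $n^{1+\gamma}$ for small $\gamma$, and the range was enlarged in~\cite{FFT}. Kanigowski and Radziwi\l\l~\cite{KR} proved density at the times $n^{2-\gamma}$ on non-compact quotients. For primes and almost primes see~\cite{SU,Mc,FKR}. We know of no earlier result giving equidistribution of every horocycle orbit at the squares, over any local field. For $\kappa\ge2$, Theorem~\ref{main} is a version of Bergelson's polynomial ergodic theorem~\cite{Be} which holds at every point.

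The hypothesis $p\nmid D$ cannot simply be dropped. If $Q=T^p$ and $\Gamma=\SL_m(A)$, then $u(Q(a))$ preserves the proper closed set $\SL_m(k^p)\Gamma/\Gamma$. We do not treat small $q$, and in the non-uniform case we do not settle equidistribution for points with very deep cusp excursions.

The proof is geometric. We compare the sparse sum with the average over a full piece of the orbit by means of a Lefschetz theorem. Its hypothesis is that a certain map to a moduli stack of vector bundles on $\mathbb P^1$ is smooth outside a set of codimension proportional to $r$. Rescaling $\tau$ reduces this to a problem in which the base point has disappeared and only the leading terms of the $Q_i$ remain. That problem is solved in Section~\ref{sec:trans} by moving the roots of $a$ one at a time.

Several ingredients come from earlier work. Equidistribution of bundles on $\mathbb P^1$ was studied cohomologically by Shende and Tsimerman~\cite{ST} and Sawin~\cite{Sa2}. Lemma~\ref{lefschetz} is a variant of Katz's appendix to~\cite{Ho}. Working with the roots of a polynomial and the sign representation follows~\cite{HM,Sa1}, and taking $q$ large to absorb Betti numbers is as in~\cite{Sa1,SS}. Section~\ref{sec:trans} is in the spirit of results on stability along isomonodromic deformations~\cite{BHH,LL}, and uses degrees of filtered vector spaces as in~\cite{FW}.

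\section{Notation and Preliminary}\label{sec:notation}

Let $F$ be an algebraic closure of $\Fq$. For $\ell\ge1$ let $\cK_\ell=G\cap(1+\tau^\ell M_m(O))$. We use the same symbol for the analogous group over any $\Fq$-algebra.

The height is at least $1$, is bounded on compact sets, and satisfies $\hgt(g'g)\le\|g'\|\|g'^{-1}\|\hgt(g)$. If $\mathcal D$ is a division algebra then $\hgt\equiv1$, since $|\det\xi|\ge1$ for $0\ne\xi\in\cR$. So part (i) of Theorem~\ref{main} is a case of the estimate in part (ii). The condition $g\xi g^{-1}\in\tau^nM_m(O)$ is $\Fq$-linear in $\xi$. Hence the height does not change if $\xi$ is allowed to range over $\cR\otimes F$.

Put $s_*=\tau^{1-m}s^m\in G$. There is $\delta_1>0$ such that
\begin{equation}\label{mixing}
|\langle s_*^n\phi,\psi\rangle|\ll_\ell q^{-\delta_1m|n|}\|\phi\|_2\|\psi\|_2
\end{equation}
for $\cK_\ell$-invariant $\phi,\psi\in L^2(X)$ of mean zero. For $m\ge3$ see~\cite{Oh}. For $m=2$ this is the usual consequence~\cite{CHH} of the spectral gap~\cite{BL}. The next proposition is proved by Margulis' thickening argument, as in~\cite[Section 2]{Mo}.

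\begin{prop}\label{continuous}
Let $f$ be locally constant and compactly supported, and let $n\ge1$ and $\|v_0\|\le q^n$. The average of $f(u(v_0+v)x)$ over $\|v\|<q^n$ is
$$\int_Xf+O_f\big(\hgt(s^nx)^{m^2}q^{-\delta_1n}\big).$$
\end{prop}

\begin{proof}
Suppose $f$ is $\cK_\ell$-invariant and put $n'=\lfloor n/m\rfloor$. Conjugating by $s_*^{n'}$ shows that the quantity in question is an average of integrals $\int_{U\cap\cK_\ell}f(s_*^{-n'}uy)\,du$. Here $y=u(v')s_*^{n'}x$ with $v'$ bounded, so $\hgt(y)\ll\hgt(s^nx)$.

We have $\cK_\ell=\cK_\ell^-(U\cap\cK_\ell)$, where $\cK_\ell^-$ is the block lower triangular part, and $s_*^{-n'}\cK_\ell^-s_*^{n'}\subset\cK_\ell$. So each integral equals $\langle s_*^{n'}f,\psi_y\rangle$, where $\psi_y$ is the characteristic function of $\cK_\ell y$ normalized to have integral one. Distinct elements of the stabilizer of $y$ differ by a matrix of norm at least $\hgt(y)^{-1}$. Thus at most $(q\hgt(y))^{m^2}$ of them lie in $\cK_\ell$, and $\|\psi_y\|_2^2\ll\hgt(y)^{m^2}$. Now apply~\eqref{mixing}.
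\end{proof}

By a sheaf we mean a constructible $\Ql$-sheaf, for a fixed prime $l\ne p$. Cohomology is taken after base change to $F$. For a sheaf $\cG$ on an $\Fq$-scheme $V$, we write $t_\cG$ for its trace function and put $b(V,\cG)=\sum_n\dim H^n_c(V,\cG)$.

If $\iota:W_0\to W$ is the inclusion of a linear subspace of codimension $c$ in an affine space, then $\iota^!\Ql=\Ql(-c)[-2c]$. This gives the Gysin morphism
\begin{equation}\label{gysin}
\iota^*\cG(-c)[-2c]\longrightarrow\iota^!\cG .
\end{equation}

\begin{lem}\label{lefschetz}
Let $\Gm$ act on $W=\AA^d\times\AA^c$ with a positive weight on each coordinate, and let $W_0=\AA^d\times\{0\}$. Let $\cG$ be a $\Gm$-equivariant sheaf on $W$, mixed of weights $\le0$. Suppose that~\eqref{gysin} is an isomorphism outside a closed subset of $W_0$ of dimension at most $e$. Then
$$\Big|\sum_{W_0(\Fq)}t_\cG-q^{-c}\sum_{W(\Fq)}t_\cG\Big|\le\big(b(W_0,\cG)+b(W,\cG)\big)\,q^{(d+e+1)/2}.$$
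\end{lem}

\begin{proof}
For an equivariant complex on a space contracted by $\Gm$ to a point, cohomology with compact supports is the $!$-stalk at that point~\cite{Sp,Br}. We apply this to $\cG$ and to $\iota^!\cG$, which have the same $!$-stalk at the origin. It follows that $R\Gamma_c(W_0,\iota^!\cG)\to R\Gamma_c(W,\cG)$ is an isomorphism.

Let $\mathcal C$ be the cone of~\eqref{gysin}. We have $\cG\in{}^pD^{\le d+c}$. Restriction by $!$ to a hyperplane raises the perverse degree by at most one~\cite[4.1.10]{BBD}, so $\iota^!\cG\in{}^pD^{\le d+2c}$. The same bound holds for $\iota^*\cG[-2c]$, and hence for $\mathcal C$. The support of the $n$-th cohomology sheaf of $\mathcal C$ therefore has dimension at most $\min(e,d+2c-n)$. Consequently $H_c^n(W_0,\mathcal C)=0$ for $n>d+2c+e$.

We obtain Frobenius-equivariant isomorphisms $H^n_c(W_0,\cG)(-c)\cong H^{n+2c}_c(W,\cG)$ for $n>d+e+1$. These degrees cancel in the trace formula. In the remaining degrees we use Deligne's theorem~\cite{De} that $H^n_c$ has weights at most $n$.
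\end{proof}

On the space $\AA^n$ of monic polynomials $b$ of degree $n$, let $\cL(b)$ be the sign-isotypic summand of the direct image of $\Ql$ under the finite map $z\mapsto\prod(t-z_\alpha)$. It vanishes where $b$ has a repeated root. Elsewhere it is the quadratic Kummer sheaf of the discriminant, since $p$ is odd. Its trace function is $(-1)^n\mu(b)$.

\begin{lem}\label{betti}
Let $V\subset\AA^N$ be defined by $N'$ equations of degree at most $e$, where $e\ge3$. Let $b_1,\dots,b_{m-1}$ be monic polynomials of degree at most $r$ whose lower coefficients are among the coordinates. Then
$$b\big(V,\textstyle\bigotimes_j\cL(b_j)\big)\le3(e+2)^{N+N'+11mr}.$$
\end{lem}

\begin{proof}
Katz~\cite[Theorem 12]{Ka} proved the bound $3(e+2)^{N+N'}$ when the coefficient sheaf is the Artin--Schreier sheaf of a linear form. We reduce to this case.

If $\deg b\le1$ then $\cL(b)$ is constant. For each $b=b_j$ of degree $n\ge2$, introduce unknown polynomials $\alpha_1,\alpha_2,\xi,\xi_1,\rho$ of degrees less than $n$, $n-1$, $n$, $2n-2$, $n$ respectively, subject to
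$$\alpha_1b'+\alpha_2b=1,\qquad \xi^2b'=\xi_1b+\rho .$$
This adds at most $6n$ variables and $5n$ equations of degree at most $3$. The first equation says that $b$ is squarefree. Then $\xi$ is arbitrary and the other unknowns are determined.

The coefficient of $t^{n-1}$ in $\rho$ is the trace of $\xi^2$ modulo $b$. This is a quadratic form in $\xi$ whose determinant is the discriminant of $b$. By the evaluation of quadratic Gauss sums, the compactly supported direct image of its Artin--Schreier sheaf is geometrically $\cL(b)[-n]$. Apply Katz's bound to the sum of these coefficients over $j$.
\end{proof}

\section{Transversality}\label{sec:trans}

This section is linear algebra. Fix $c_1,\dots,c_\kappa\in F^\times$ and abbreviate $u(c_i,\dots,c_i)$ to $u(c_i)$. Let
$$E=F\oplus\fg_1\oplus\dots\oplus\fg_\kappa,\qquad\fg_i=\fsl_m(F),\qquad N=\dim E\le Dm^2 .$$
For $y=(y_0,Y_1,\dots,Y_\kappa)\in E$ put $\varphi(y)=y_0+\sum_iD_i(Y_i)_{11}$.

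Let $h\ge1$. Let $F_h$ be the field generated over $F$ by independent variables $z_{j,\alpha}$, where $1\le j\le m-1$ and $1\le\alpha\le h$. Put
$$d_j=\prod_\alpha(1-z_{j,\alpha}\tau),\qquad\bd=\diag(d_1,\dots,d_{m-1},1).$$
For an integer $L\ge0$, let $\cS_L$ be the $F_h$-space of all $y\in E\otimes F_h(\tau)$ such that
\begin{itemize}
\item[(S1)] $y_0$ and all $\Ad(s^{-D_ih}u(c_i))Y_i$ have poles of order at most $L$ at $\tau=0$;
\item[(S2)] $y_0$ and all $\Ad(\bd^{D_i})Y_i$ are Laurent polynomials in $\tau$ with no exponent greater than $L$;
\item[(S3)] the Laurent polynomial $\varphi(y)$ vanishes at the roots of $d_1$.
\end{itemize}
These conditions form a finite linear system over $F_h$, so its solvability is unaffected by extending the field. The aim of the section is to prove

\begin{thm}\label{normal}
If $\cS_L\ne0$, then $h\le2N(L+2ND)$.
\end{thm}

The conditions are governed by $m+1$ filtrations of $E$. For $0\ne v\in F^m$ let
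$$\fn(v)=\{Y\in\fsl_m:YF^m\subset Fv,\ Yv=0\},\qquad\fp(v)=\{Y\in\fsl_m:Yv\in Fv\}.$$
Let $e_1,\dots,e_m$ be the standard basis of $F^m$. Put $v_{i,0}=u(-c_i)e_m$, and $v_{i,j}=e_j$ for $1\le j\le m$. For each $i$, any $m$ of these $m+1$ vectors are linearly independent.

For $0\le j\le m$, the $j$-th decreasing filtration $E_j^{\ge n}$ is the direct sum of the following filtrations. The summand $F$ has weight $0$. On $\fg_i$, the steps $\fn(v_{i,j})\subset\fp(v_{i,j})\subset\fg_i$ have weights $D_i$, $0$, $-D_i$. For a subspace $V\subset E$, let $\omega_j(V)$ be the sum of the weights of the induced filtration, counted with multiplicity. Put $\epsilon(V)=1$ if $\varphi$ is nonzero on $V\cap E_1^{\ge0}$, and $\epsilon(V)=0$ otherwise.

\begin{prop}\label{stable}
Every nonzero subspace $V\subset E$ satisfies $\sum_{j=0}^m\omega_j(V)-\epsilon(V)\le-1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{normal} modulo Proposition~\ref{stable}]
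Let $V_L$ be the $F_h(\tau)$-span of $\cS_L$. These spaces increase with $L$ and have dimension between $1$ and $N$. So there is $L'$ with $L\le L'\le L+2ND$ and $V_{L'}=V_{L'+2D}$. We claim that $V_{L'}$ is defined over $F$.

Let $z$ be one of the variables $z_{j,\alpha}$, and replace it by a new variable $z'$. Suppose $y$ solves the new system with parameter $L'$. Then
$$(1-z\tau)^D(1-z'\tau)^D\,y$$
solves the original system with parameter $L'+2D$. Indeed, (S1) does not involve $\bd$. In (S2), each entry changes by a power of $(1-z\tau)/(1-z'\tau)$ with exponent between $-D$ and $D$. In (S3), the scalar factor supplies the one root that may be missing.

Hence substituting $z'$ for $z$ carries $V_{L'}$ into $V_{L'+2D}=V_{L'}$. So the ratios of the Pl\"ucker coordinates of $V_{L'}$ do not depend on $z$. As $z$ was arbitrary, they lie in $F(\tau)$. For $\lambda\in F^\times$, the substitution $\tau\mapsto\lambda\tau$, $z_{j,\alpha}\mapsto\lambda^{-1}z_{j,\alpha}$ preserves the system. The ratios are therefore constant, which proves the claim.

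Write $V_{L'}=V\otimes F_h(\tau)$ with $0\ne V\subset E$. Choose a basis of $V_{L'}$ inside $\cS_{L'}$, and let $\Theta\in F_h(\tau)^\times$ be its determinant with respect to a basis of $V$. We bound the pole orders of $\Theta$, counting zeros negatively.

Expand $y\in\cS_{L'}$ as $\sum_ny^{(n)}\pi^{-n}$ in a local parameter $\pi$ at a given place. All coefficients $y^{(n)}$ lie in $V\otimes F_h$. At a root of $d_j$, condition (S2) says that $y^{(n)}\in E_j^{\ge n}$ for all $n$. Taking a basis of $V$ adapted to this filtration, we see that $\Theta$ has pole order at most $\omega_j(V)$ there.

For $j=1$, the form $\varphi$ vanishes on $E_1^{\ge1}$, and (S3) says in addition that $\varphi(y^{(0)})=0$. This improves the bound to $\omega_1(V)-\epsilon(V)$.

In the same way, (S1) bounds the pole order at $\tau=0$ by $h\omega_0(V)+NL'$. At $\tau=\infty$ the matrix $\bd s^{-h}$ is a unit, and (S2) gives the bound $h\omega_m(V)+NL'$. There are no other poles. The orders of a rational function sum to zero, so
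$$0\le h\Big(\sum_{j=0}^m\omega_j(V)-\epsilon(V)\Big)+2NL'\le-h+2NL' .\qedhere$$
\end{proof}

To prove the proposition we first consider a single summand.

\begin{lem}\label{one-factor}
Let $v_0,\dots,v_m\in F^m$ be such that any $m$ of them are independent. Then $\fsl_m=\bigoplus_j\fn(v_j)$. Moreover, for every subspace $V\subset\fsl_m$,
$$\sum_{j=0}^m\Big(\dim V\cap\fn(v_j)-\dim V/(V\cap\fp(v_j))\Big)\le0,$$
with equality only if $V=0$ or $V=\fsl_m$.
\end{lem}

\begin{proof}
Rescale the vectors so that $\sum v_j=0$. Up to scalars this is their only linear relation. The elements of $\fn(v_j)$ are the $v_j\otimes\phi$ with $\phi(v_j)=0$. If $\sum v_j\otimes\phi_j=0$, then all $\phi_j$ are equal, so they vanish on every $v_j$ and are zero. Thus the sum of the $\fn(v_j)$ is direct, and its dimension is $m^2-1$.

Write $V\cap\fn(v_i)=v_i\otimes\Psi_i$. Draw an arrow $i\to j$ when $\Psi_i(v_j)\ne0$. Let $n_1$ be the number of $i$ with $\Psi_i\ne0$, and let $n_2$ be the number of $j$ which receive $m$ arrows.

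If $\Psi_i\ne0$, the relation $\sum v_j=0$ shows that $\dim\Psi_i$ is at most the number of arrows leaving $i$, minus one. The space $V/(V\cap\fp(v_j))$ is the image of $Vv_j$ in $F^m/Fv_j$, and this image contains $v_i$ whenever $i\to j$. So its dimension is at least the number of arrows entering $j$, minus one if that number is $m$. Hence the sum in the lemma is at most $n_2-n_1$.

If $n_2=0$, the sum is at most $0$. Equality forces $V\subset\bigcap\fp(v_j)$, which consists of scalars and is zero because $p\nmid m$. If $n_2=1$, then $n_1\ge m$ and the sum is negative. If $n_2\ge2$, then $n_1=m+1$ and the sum is at most $0$. Equality then forces all arrows to be present and $\dim\Psi_i=m-1$ for all $i$, so $V=\fsl_m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stable}]
Put $\fg_0=F$ and $E(i)=\fg_0\oplus\dots\oplus\fg_i$. Let $V(i)$ be the projection of $V\cap E(i)$ to $\fg_i$. For each $j$, the filtration that $V(i)$ receives as a quotient of $V\cap E(i)$ is contained in the one induced from $\fg_i$. By Lemma~\ref{one-factor},
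$$\sum_j\omega_j(V)\le\sum_i\sum_j\omega_j(V(i))\le0 .$$
If the left side is negative we are done. Otherwise each $V(i)$ is $0$ or $\fg_i$, and its quotient filtrations coincide with the induced ones. We must show that $\epsilon(V)=1$.

Let $i$ be minimal with $V(i)\ne0$. If $i=0$, then $F\subset V$ and $\epsilon(V)=1$. If $i\ge1$, every element of $\fn(v_{i,j})\subset\fg_i$ lifts to a vector of $V\cap E(i)$ of $j$-th weight at least $D_i$. The degrees are increasing, so all weights on $E(i-1)$ are smaller than $D_i$. The lift is therefore the element itself. These elements span $\fg_i$, so $\fg_i\subset V$. Since $p\nmid D_i$, the form $\varphi$ is nonzero on the diagonal matrices of $\fg_i$, and these lie in $E_1^{\ge0}$.
\end{proof}

\section{Proof of Theorem~\ref{main} and equidistribution}\label{sec:proof}

We start with some reductions. Passing to a finite cover, assume $\Gamma=\Gamma(\fa)$. By linearity, assume that $f_i$ is the characteristic function of $\cK_\ell g_i'\Gamma/\Gamma$, where $q^\ell>\hgt(g_i')$. Write $x_i=g_i\Gamma$ with $g_i$ in a fixed compact set. Implied constants may depend on these fixed data and on the $Q_i$. They do not depend on $r$, which we may assume large. Put
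$$\mathcal H=\max_i\hgt(s^{D_ir}x_i),\qquad\delta_0=1/(5m^3D^2).$$

There are $c_i\in\Fq^\times$ and $n_i=D_ir+O(1)$ such that $|Q_i(a)-c_it^{n_i}|<q^{n_i}$ for all $a\in\cM_r$. Let $I_i$ be the average of $f_i(u(v)x_i)$ over the ball of all $v$ with $|v_j-c_it^{n_i}|<q^{n_i}$ for every $j$.

For $0\le e\le r$ and $a\in\cM_r$, let $w_e(a)=\sum_{b\in\cM_e,\,b\mid a}\mu(b)$. Its mean $\bar w_e$ over $\cM_r$ is $1$, $-1$, $0$ according as $e=0$, $e=1$, $e\ge2$.

\begin{thm}\label{compare}
Uniformly in $0\le e_1,\dots,e_{m-1}\le r$, we have
$$\frac1{q^{(m-1)r}}\sum_{a\in\cM_r^{m-1}}\prod_jw_{e_j}(a_j)\prod_if_i\big(u(Q_i(a))x_i\big)=\prod_j\bar w_{e_j}\prod_iI_i+O\big(\mathcal H^{1/2}q^{-\delta_0r/2}\big).$$
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main} modulo Theorem~\ref{compare}]
On $\cM_r$ we have $1=w_0$, $\mu=w_r$ and $\Lambda=-\sum_ee\,w_e$. Expanding the weights multiplies the error by at most $O(r^{2m})$ and gives the main term $\bar w\prod I_i$. Since $0\le I_i\le1$, Proposition~\ref{continuous} gives $\prod I_i=\prod\int f_i+O(\mathcal H^{m^2}q^{-\delta_1r})$. Any $\delta<\min(\delta_0/2,\delta_1)$ will do.
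\end{proof}

We prove Theorem~\ref{compare} in five steps.

\medskip\noindent\textbf{Step 1: a variety.}
Let $P\cong\AA^{(m-1)r}$ parametrize tuples $(b_j,\tilde b_j)_j$ of monic polynomials of degrees $e_j$ and $r-e_j$. Put $a_j=b_j\tilde b_j$ and $\cL=\bigotimes_j\cL(b_j)$. Let $B$ be the affine space of tuples $\beta=(\beta_i)_i$, where
$$\beta_i=\sum_{\alpha=1}^{n_i+\ell-1}\beta_{i,\alpha}t^{n_i-\alpha},\qquad\beta_{i,\alpha}\in\AA^{m-1}.$$
Let $Z\to P\times B$ be the $\Fq$-scheme of tuples $\gamma_1,\dots,\gamma_\kappa\in1+\fa\cR$ such that
\begin{equation}\label{Z}
u(Q_i(a)+\beta_i)\,g_i\gamma_ig_i'^{-1}\in1+\tau^\ell M_m(O)\qquad(1\le i\le\kappa),
\end{equation}
where coefficients may be taken in any $\Fq$-algebra.

The determinant of $\gamma_i$ is a polynomial in $t$ which is congruent to $1$ modulo $\tau^\ell$, so it equals $1$. If $\gamma_i$ and $\tilde\gamma_i$ are two solutions over $F$, then $g_i'(\gamma_i^{-1}\tilde\gamma_i-1)g_i'^{-1}\in\tau^\ell M_m(F[[\tau]])$. By the choice of $\ell$ this forces $\gamma_i=\tilde\gamma_i$. Thus $Z\to P\times B$ is injective on geometric points.

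Let $\cG_1$ be the tensor product of $\cL$ with the compactly supported direct image of $\Ql$ from $Z$. It is a sheaf of weight zero, with trace function
$$(-1)^{\sum e_j}\prod_j\mu(b_j)\prod_if_i\big(u(Q_i(a)+\beta_i)x_i\big).$$
Up to the common sign, its mean over $P(\Fq)\times\{0\}$ is the left side of Theorem~\ref{compare}. Its mean over $(P\times B)(\Fq)$ is the main term, because averaging over $\beta$ gives $\prod I_i$ for each $a$.

Condition~\eqref{Z} confines $\gamma_i$ to a subspace of $\cR$ of dimension at most $m^2n_i+O(1)$. It consists of at most $2m^2n_i+O(1)$ equations of degree at most $2D+1$. As $\sum n_i\le D^2r+O(1)$, Lemma~\ref{betti} gives
\begin{equation}\label{betti-bound}
b(P\times\{0\},\cG_1)+b(P\times B,\cG_1)\ll(2D+3)^{10m^2D^2r}\le q^{\delta_0r/2}.
\end{equation}
This is the only place where we need $q$ to be large.

\medskip\noindent\textbf{Step 2: a cone.}
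Let $W=P\times B\times\AA^1$, with last coordinate $\lambda$, and let $W_0=\{\beta=0\}$. Let $\widetilde W\supset\widetilde W_0$ be the corresponding spaces with $P$ replaced by the space of roots $z=(z_{j,\alpha})$. Thus $a_j=\prod_{\alpha\le r}(t-z_{j,\alpha})$, and $b_j$ is the product of the first $e_j$ factors.

Let $\Gm$ act with weight $1$ on $\lambda$ and on each root, and with weight $\alpha$ on $\beta_{i,\alpha}$. The finite map $\widetilde W\to W$ is equivariant for an action on $W$ with positive weights.

The action identifies $\{\lambda\ne0\}$ with $\{\lambda=1\}\times\Gm$. Using this, spread $\cG_1$ equivariantly over $\{\lambda\ne0\}$ and extend it by zero to a sheaf $\cG$ on $W$. Define $\widetilde\cG$ on $\widetilde W$ in the same way from the pullback of $Z$, without the factor $\cL$. Then $\cG$ is a direct summand of the direct image of $\widetilde\cG$. We need to know where~\eqref{gysin} is an isomorphism for $\widetilde\cG$. For this question we may work over $F$.

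\medskip\noindent\textbf{Step 3: a map to the stack of bundles.}
Put $A'=F[t]$, $O'=F[[\tau]]$ and $k'=F((\tau))$. By Tsen's theorem $\mathcal D$ splits over $F(t)$, and then every order is conjugate into $M_m(A')$. Together with the Skolem--Noether theorem, this gives $g_0\in\GL_m(k')$ and a monic $\fm\in A'$, of some degree $\nu$, such that
$$\fm M_m(A')\subset g_0^{-1}(\fa\cR\otimes F)g_0\subset g_0^{-1}(\cR\otimes F)g_0\subset M_m(A').$$
As $p\nmid m$, we may rescale $g_0$ so that $\det g_0=\tau^{n_0}$ for an integer $n_0$. Conjugation by $g_0$ identifies the determinant one elements of $1+\fa\cR$ with those elements of $\SL_m(A')$ whose reduction modulo $\fm$ lies in a certain closed subscheme $T\subset\SL_m(A'/\fm)$.

Take Birkhoff decompositions
$$s^{n_i}g_ig_0=\theta_i\,\tau^{\bj_i}\,\zeta_i,\qquad\theta_i\in\SL_m(O'),\quad\zeta_i\in\SL_m(A'),$$
where $\tau^{\bj_i}$ is diagonal with exponent vector $\bj_i\in\mathbb Z^m$. Let $J$ be the largest difference between two entries of the same $\bj_i$. For that $i$, the lattice $\Ad(s^{n_i}g_i)(\cR\otimes F)$ contains $\fm\Ad(\theta_i\tau^{\bj_i})M_m(A')$. It therefore has a nonzero element of norm at most $q^{\nu-J}$, and so
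\begin{equation}\label{J}
q^J\ll\mathcal H .
\end{equation}

Put $\fm_\lambda(t)=\lambda^\nu\fm(t/\lambda)$, so that $\fm_0=t^\nu$. Let $\fB\to\AA^1$ be the following stack. Its fibre $\fB_\lambda$ classifies rank $m$ bundles on $\mathbb P^1$, with determinant identified with $\mathcal O(n_0\infty)$, and with a compatible trivialization along the divisor $\ell\infty+\operatorname{div}\fm_\lambda$. It is an algebraic stack, smooth over $\AA^1$.

Let $R$ be an $F$-algebra. A matrix $M$ over $R((\tau))$ of determinant $\tau^{n_0}$ and an element $\eta\in\SL_m(R[t]/\fm_\lambda)$ give an $R$-point $[M,\eta]$ of $\fB$. One glues the trivial bundles on $\AA^1$ and on the formal disc at $\infty$ by $M$, and twists the trivialization along $\fm_\lambda$ by $\eta$. The isomorphisms between $[M,1]$ and $[M',\eta]$ are the $\gamma\in\SL_m(R[t])$ with $\gamma\equiv\eta\pmod{\fm_\lambda}$ and $M\gamma\in\cK_\ell M'$. The tangent space of $\fB_\lambda$ at $[M,1]$ is the usual first cohomology group
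\begin{equation}\label{tangent}
\fsl_m(k')\big/\big(\tau^\ell\fsl_m(O')+\Ad(M)\,\fm_\lambda\fsl_m(A')\big),
\end{equation}
and a variation $\partial M$ has the class of $\partial M\cdot M^{-1}$.

Write $Q_i=\sum_eQ_{i,e}(\tau)T^e$, where $T$ here is the polynomial variable, and put $\hat d_j=\prod_{\alpha\le r}(1-z_{j,\alpha}\tau)$. On $\widetilde W$ define
\begin{align*}
\sigma_i&=\Big(\sum_e(\lambda\tau)^{n_i-er}Q_{i,e}(\lambda\tau)\,\hat d_j^{\,e}\Big)_{1\le j\le m-1}+\sum_\alpha\beta_{i,\alpha}\tau^\alpha,\\
M_i&=s^{-n_i}\,u(\sigma_i)\,\theta_i(\lambda\tau)\,\tau^{\bj_i}.
\end{align*}
For large $r$ the coefficients of these series are polynomials in $(z,\beta,\lambda)$. So we obtain a morphism $\Phi=([M_i,1])_i$ from $\widetilde W$ to the $\kappa$-fold fibre product $\fB^\kappa$ over $\AA^1$. The definitions give the following three identities, in which $\hat\bd=\diag(\hat d_1,\dots,\hat d_{m-1},1)$:
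\begin{align}
M_i&=u(Q_i(a)+\beta_i)\,g_ig_0\zeta_i^{-1}&&\text{if }\lambda=1,\label{one}\\
M_i&=s^{-n_i}\,\hat\bd^{D_i}u(c_i)\hat\bd^{-D_i}\,\theta_i(0)\tau^{\bj_i}&&\text{if }\lambda=0,\ \beta=0,\label{zero}\\
M_i(\rho\cdot\xi;\tau)&=s(\rho)^{n_i}M_i(\xi;\rho\tau)\,\rho^{-\bj_i}&&\text{for }\rho\in\Gm,\ \xi\in\widetilde W.\label{homog}
\end{align}

By~\eqref{one}, the pullback of $Z$ to $\{\lambda=1\}\subset\widetilde W$ is the fibre product of $\Phi$ with the morphism
$$T^\kappa\to\fB_1^\kappa,\qquad(\eta_i)_i\mapsto([g_i'g_0,\zeta_i\eta_i])_i .$$
Now rescale the coordinate on $\mathbb P^1$, and change the trivializations by the constant diagonal matrices in~\eqref{homog}. This identifies the part of $\fB^\kappa$ over $\Gm$ with $\fB_1^\kappa\times\Gm$, and it identifies $\Phi$ there with $\Phi|_{\lambda=1}\times\mathrm{id}$. By base change, $\widetilde\cG=\Phi^*\mathcal F$, where $\mathcal F$ is the compactly supported direct image of $\Ql$ under $T^\kappa\times\Gm\to\fB^\kappa$. (For sheaves on stacks see~\cite{LO}; alternatively, pull back to a smooth atlas.)

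Let $\Sigma\subset\widetilde W_0$ be the closed set where $\Phi|_{\widetilde W_0}$ is not smooth. At a point of $\widetilde W_0\setminus\Sigma$, both $\Phi$ and $\Phi|_{\widetilde W_0}$ are smooth. By relative purity, \eqref{gysin} is an isomorphism for $\Phi^*\mathcal F$ at such a point. The Gysin morphism is functorial and commutes with direct image under the finite map $\widetilde W_0\times B\to W_0\times B$. Hence \eqref{gysin} is an isomorphism for $\cG$ outside the image of $\Sigma$.

\medskip\noindent\textbf{Step 4: the dimension of $\Sigma$.}
A point of $\widetilde W_0$ lies in $\Sigma$ exactly when the derivatives of $(M_i)_i$ with respect to the roots fail to span the sum over $i$ of the spaces~\eqref{tangent}. By~\eqref{homog}, $\Sigma$ is $\Gm$-stable. Each of its irreducible components therefore contains the origin and meets $\{\lambda=0\}$. So $\dim\Sigma\le\dim\Sigma_0+1$, where $\Sigma_0=\Sigma\cap\{\lambda=0\}\subset\AA^{(m-1)r}$.

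Let $\Delta$ be the smaller of $r$ and the codimension of $\Sigma_0$. We claim that
\begin{equation}\label{codim}
\Delta\ge2\delta_0r-J-O(1).
\end{equation}
We may assume $\Delta<r$. Let $z$ be a geometric generic point of a component of $\Sigma_0$ of codimension $\Delta$. We extend scalars to its field of definition without changing notation. All but $\Delta$ of the coordinates of $z$ form a transcendence basis. So we can select $h=r-\Delta$ roots of each $a_j$ in such a way that all the selected roots are algebraically independent. Form $d_j$ and $\bd$ from the selected roots, as in Section~\ref{sec:trans}.

Pair $\fsl_m(k')$ with itself by taking the coefficient of $\tau$ in the trace of the product. This pairing is perfect because $p\nmid m$. The annihilator of $\tau^\ell\fsl_m(O')$ is $\tau^{2-\ell}\fsl_m(O')$, and that of $t^\nu\fsl_m(A')$ is $t^{-\nu}\fsl_m(A')$. As $z\in\Sigma_0$, there is a nonzero tuple $(\Xi_i)_i$, orthogonal to all the derivatives $(\partial M_i\cdot M_i^{-1})_i$, such that
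$$\Xi_i\in\tau^{2-\ell}\fsl_m(O'),\qquad\Ad(M_i^{-1})\Xi_i\in t^{-\nu}\fsl_m(A').$$
Define $Y_i$ by $\Xi_i=\Ad(s^{-n_i}\hat\bd^{D_i}u(c_i))Y_i$. Since $\hat\bd$ is a diagonal unit at $\tau=0$, and by~\eqref{zero}, we have:
\begin{itemize}
\item $\Ad(s^{-n_i}u(c_i))Y_i$ has a pole of order at most $\ell$ at $\tau=0$;
\item $\Ad(\hat\bd^{D_i})Y_i=\Ad(\theta_i(0)\tau^{\bj_i}M_i^{-1})\Xi_i$ is a Laurent polynomial with no exponent greater than $\nu+J$.
\end{itemize}

Let $z_*$ be a selected root of $a_1$, and let $\partial=\partial/\partial z_*$. Put $u_i=\hat\bd^{D_i}u(c_i)\hat\bd^{-D_i}$. Then
$$\partial M_i\cdot M_i^{-1}=\Ad(s^{-n_i})\big(\Omega_i-\Ad(u_i)\Omega_i\big),\qquad\Omega_i=-\frac{D_i\tau}{1-z_*\tau}\diag(1,0,\dots,0).$$
Put $P_1=\sum_iD_i(Y_i)_{11}$, which is a Laurent polynomial, and $P_2=\sum_iD_i(\Xi_i)_{11}$. Orthogonality says that $(P_1-P_2)/(1-z_*\tau)$ has zero constant term. Equivalently, $(P_1-P_2)_{\le0}$ vanishes at $\tau=1/z_*$, where the subscript indicates which exponents are kept. Set
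$$y_0=-(P_2)_{\le0}-(P_1)_{>0},\qquad y=(y_0,Y_1,\dots,Y_\kappa)\ne0 .$$
The exponents of $y_0$ lie between $-\ell$ and $\nu+J$. Moreover $\varphi(y)=(P_1-P_2)_{\le0}$ vanishes at all the roots of $d_1$.

It remains to remove the unselected roots. Multiply $y$ by $\prod_j(\hat d_j/d_j)^D$. The result satisfies (S3). It satisfies (S2) with $L=\nu+J+mD\Delta$, because the scalar factor clears the denominators in $\Ad(\bd/\hat\bd)^{D_i}$. It satisfies (S1) with $L=D\Delta+O(1)$, because $n_i-D_ih=D_i\Delta+O(1)$. Hence $\cS_L\ne0$ for some $L=mD\Delta+J+O(1)$, and Theorem~\ref{normal} gives
$$r-\Delta\le2N(mD\Delta+J)+O(1).$$
Since $2NmD+1\le2m^3D^2+1\le1/(2\delta_0)$, this implies~\eqref{codim}.

\medskip\noindent\textbf{Step 5: conclusion.}
Apply Lemma~\ref{lefschetz} to $\cG$ with $d=(m-1)r+1$ and $e=d-\Delta$. Passing from $\cG_1$ to $\cG$ multiplies both trace sums by $q-1$, and it doubles both sums of Betti numbers. Divide by $(q-1)q^{(m-1)r}$. By~\eqref{betti-bound}, \eqref{J} and~\eqref{codim}, the two means in Step 1 differ by
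$$\ll q^{\delta_0r/2}q^{-\Delta/2}\ll\mathcal H^{1/2}q^{-\delta_0r/2}.$$
This proves Theorem~\ref{compare}, and with it Theorem~\ref{main}.\qed

\begin{proof}[Proof of Corollary~\ref{corollary}]
Part (a) is Theorem~\ref{main}(i) with $w=1$ and $w=\Lambda$, since proper prime powers contribute a negligible amount. The first assertion of (b) follows from Theorem~\ref{main}(ii) in the same way.

For the second assertion of (b), we may take $\Gamma$ to be commensurable with $\SL_2(A)$. Write $x=g\Gamma$ and suppose that $s_*^nx$ diverges as $n\to\infty$. A unimodular lattice in $k^2$ has at most one line of vectors of norm less than $1$. So a single nonzero vector of $gA^2$ remains short under $s_*^n$ for all large $n$. This vector is fixed by $U$, and hence $x$ is periodic. For non-periodic $x$, therefore, $\hgt(s^{Dr}x)$ is bounded along a sequence of $r$, and Theorem~\ref{main}(ii) applies along that sequence.

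For (c), write $g=u(v)g'$, where $v$ is the last column of $g$ above the diagonal and $g'$ depends only on the other entries. Fix $g'$ and apply Theorem~\ref{main}(i) at the point $g'x$. The estimate is uniform in the point, so we may average over $g'$.
\end{proof}

\end{document}
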